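# Fixed-spectrum Wehrl inequalities for SU(1,1) and the Lieb–Solovej majorization conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lieb and Solovej proved the sharp $L^p$ bound for coherent state transforms of $SU(1,1)$ and the $ax+b$ group when $p$ is an even integer. They conjectured its extension to all convex functionals, which Kulikov proved, and a stronger majorization statement for quantum channels. We prove the majorization conjecture. We also prove the sharp Wehrl inequality for mixed states of any prescribed spectrum and determine all optimizers. Finally, we show that hyperbolic discs are the only maximizers of each partial sum of eigenvalues of a localization operator. The proofs rest on a degree argument on a Grassmannian.

## 1. Introduction

### Setting

For $\nu>0$ let $H_\nu$ be the Hilbert space of holomorphic functions on the unit disc $\mathbb D$ with orthonormal basis
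$$e_j=\kappa_j^\nu z^j,\qquad \kappa_j^\nu=\sqrt{(\nu)_j/j!},\qquad j\ge0,$$
where $(\nu)_j=\nu(\nu+1)\cdots(\nu+j-1)$. Inner products are linear in the second variable. Let $\Pi_n$ be the orthogonal projection onto $E_n=\operatorname{span}(e_0,\dots,e_{n-1})$. The *coherent states* are the unit vectors
$$k_w=\frac{(1-|w|^2)^{\nu/2}}{(1-\bar wz)^{\nu}}=(1-|w|^2)^{\nu/2}\sum_j\kappa_j^\nu\,\bar w^je_j,\qquad w\in\mathbb D .$$
Let $dm=\pi^{-1}(1-|w|^2)^{-2}dA$ be the invariant measure. For $\nu>1$, $H_\nu$ is a weighted Bergman space, and
$$(\nu-1)\int_{\mathbb D}|k_w\rangle\langle k_w|\,dm(w)=I .\tag{1}$$
An automorphism $g$ of $\mathbb D$ acts by the unitary $U_gf=((g^{-1})')^{\nu/2}f\circ g^{-1}$, which maps $k_w$ to $k_{g(w)}$ up to a phase. We call $U_g\rho U_g^*$ a *translate* of $\rho$.

For a positive trace class operator $\rho$, let $\lambda_0(\rho)\ge\lambda_1(\rho)\ge\cdots$ be its eigenvalues, and put
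$$S_n(\rho)=\sum_{j<n}\lambda_j(\rho),\qquad \rho^\downarrow=\sum_j\lambda_j(\rho)|e_j\rangle\langle e_j|,\qquad u_\rho(w)=\langle k_w,\rho k_w\rangle .$$
By Ky Fan's principle, $S_n(\rho)$ is the maximum of $\operatorname{tr}Q\rho$ over orthogonal projections $Q$ of rank $n$. We write $\rho\prec\sigma$ if the traces agree and $S_n(\rho)\le S_n(\sigma)$ for all $n$.

For $\nu,\mu>0$, the rule $Jk_w=k_w\otimes k_w$ preserves inner products. It therefore defines an isometry $J:H_{\nu+\mu}\to H_\nu\otimes H_\mu$, and $J^*(f\otimes g)=fg$. For $\nu>1$ the *Lieb–Solovej channel* is
$$\Phi_{\nu,\mu}(\rho)=\frac{\nu-1}{\nu+\mu-1}\,J^*(\rho\otimes I)J .$$
It commutes with translations, and it preserves the trace by (1).

### Previous results

Consider the inequality
$$\int G(|\langle k_w,f\rangle|^2)\,dm\le\int G\big((1-|w|^2)^\nu\big)\,dm,\qquad \|f\|=1,\quad \nu>1.\tag{2}$$
The main theorem of Lieb and Solovej [15] is (2) for $G(t)=t^q$ with $q$ a positive integer; see also Burbea [3]. Kulikov [12] proved (2) for all convex $G$. The optimizers were characterized by Frank [7] and by Kulikov, Nicola, Ortega-Cerdà and Tilli [13]. Ramos and Tilli [18] proved the corresponding Faber–Krahn inequality, and its stability is proved in [8]. A recent preprint of Kalaj [11] extends (2) to $SU(n,1)$.

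All these results compare a state with a single coherent state. They do not give the sharp bound for a prescribed spectrum of rank at least two.

Fixed-spectrum results are known in the other two model geometries. For the Heisenberg group they are due to De Palma, Trevisan and Giovannetti [5] and De Palma [4]. Abreu [1] deduced the inequality for eigenvalue sums conjectured in [17], and in [2] he treated $SU(2)$.

Conjecture 6.1 of [15] states that the output of a coherent state under $\Phi_{\nu,\mu}$ majorizes every other output. It implies (2) in the limit $\mu\to\infty$; see [15, 9]. The $SU(2)$ analogue is proved in [14], whereas the analogue for general representations of $U(d)$ is false [19]. To my knowledge, both this conjecture and the fixed-spectrum problem for $SU(1,1)$ have remained open.

### New results

**Theorem A (Wehrl inequality at fixed spectrum).** Let $\rho\ne0$ be a positive trace class operator on $H_\nu$.

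(a) For all $\nu>0$ and $t>0$,
$$\int(u_\rho-t)_+\,dm\le\int(u_{\rho^\downarrow}-t)_+\,dm .$$
If $t<\|\rho\|$, equality holds if and only if $\rho$ is a translate of $\rho^\downarrow$.

(b) Let $\nu>1$, and let $G$ be continuous and convex on $[0,\|\rho\|]$ with $G(0)=0$. Then
$$\int G(u_\rho)\,dm\le\int G(u_{\rho^\downarrow})\,dm .$$
If $G$ is not linear and the right side is finite, equality holds if and only if $\rho$ is a translate of $\rho^\downarrow$.

The rank one case of (b) is Kulikov's inequality (2), with its optimizers. The choice $G(t)=t\log t$ identifies the states of least Wehrl entropy for each spectrum.

**Theorem B (channels).** Let $\nu>1$, and let $\rho$ be a density operator on $H_\nu$.

(a) If $\mu$ is a positive integer, then $\Phi_{\nu,\mu}(\rho)\prec\Phi_{\nu,\mu}(\rho^\downarrow)$.

(b) For every real $\mu>0$ and every $w\in\mathbb D$, we have $\Phi_{\nu,\mu}(\rho)\prec\Phi_{\nu,\mu}(|k_w\rangle\langle k_w|)$. Explicitly,
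$$S_n(\Phi_{\nu,\mu}(\rho))\le\frac{\nu-1}{\nu+\mu-1}\sum_{j<n}\frac{(\mu)_j}{(\nu+\mu)_j}\qquad(n\ge1).$$

The space $\mathcal D_K$ of [15] is $H_{K+1}$, and the channel $\Phi^L$ there is $\Phi_{K+1,L+1}$, with $K\ge1$ needed for normalization. (Its output space is generated by $e_0\otimes e_0$. It is labelled $\mathcal D_{K+L}$ in [15], but its lowest weight identifies it as $\mathcal D_{K+L+1}$.) Thus **Theorem B proves Conjecture 6.1 of [15]**. It also extends the conjecture to real parameters and refines it at fixed spectrum.

For a measurable set $\Omega$ of finite measure, define the localization operator on $H_\nu$ by
$$T^\nu_\Omega=\int_\Omega|k_w\rangle\langle k_w|\,dm(w).$$
Its trace is $m(\Omega)$.

**Theorem C (eigenvalue sums).** Let $\nu>0$, $n\ge1$ and $m(\Omega)=s\in(0,\infty)$. Then
$$S_n(T^\nu_\Omega)\le\sum_{j<n}\frac{(\nu)_j}{j!}\int_0^{s/(1+s)}y^j(1-y)^{\nu-2}\,dy .$$
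Equality holds if and only if $\Omega$ is a hyperbolic disc, up to a null set.

The case $n=1$, $\nu>1$ is the theorem of Ramos and Tilli.

To compare directly with the main theorem of [15], let $h_f(a,b)$ be the affine coherent state transform with parameter $\alpha>0$ defined there, and put $\nu=2\alpha+1$. The Laplace and Cayley transforms identify $L^2(\mathbb R_+)$ with $H_\nu$ [15, §4]. Under this identification $|h_f|^2=\alpha|\langle k_w,f\rangle|^2$ and $a^{-2}da\,db=2\,dm$. Applying Theorem A to a projection gives the following.

**Corollary D.** If $f_1,\dots,f_n$ are orthonormal in $L^2(\mathbb R_+)$ and $q>1$ is real, then
$$\iint\Big(\sum_{i=1}^n|h_{f_i}(a,b)|^2\Big)^q\frac{da\,db}{a^2}\le2\alpha^q\int_0^1\Big(\sum_{j<n}\frac{(\nu)_j}{j!}y^j\Big)^q(1-y)^{\nu q-2}\,dy .$$
Equality holds if and only if the $f_i$ span the same space as the functions $k\mapsto k^{\alpha+j}e^{-\zeta k}$, $0\le j<n$, for some $\zeta$ with $\operatorname{Re}\zeta>0$.

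The main theorem of [15] is the case $n=1$ with integer $q$. Section 7 gives two more sharp inequalities for orthonormal systems.

### Method

Passing from channels to Wehrl inequalities by a semiclassical limit is the idea of [14]. Comparing $\rho$ with $\rho^\downarrow$ through a closed system of inequalities for the sums $S_n$ follows [5, 2].

For $SU(2)$, one step of the channel is a sum of two positive terms. For $SU(1,1)$ it has infinitely many. Its inverse has only two, but they have opposite signs. The new ingredient, Lemma 1, controls the negative term. For $n=1$ it is akin to the conformal centre of mass normalization of Hersch [10] and Douady–Earle [6]. We use neither (2) nor an isoperimetric inequality.

## 2. The key lemma

All projections are orthogonal, $P^\perp=I-P$, and $\|\cdot\|_2$ is the Hilbert–Schmidt norm.

**Lemma 1.** Let $b,c$ be operators on $\mathbb C^d$ with $b^*b-c^*c=I$, and let $1\le n<d$. For every projection $P$ of rank $n$ there is a projection $Q$ of rank $n$ such that
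$$b^*Qb-c^*Qc=P+A-C,\qquad A=PAP\ge0,\qquad C=P^\perp CP^\perp\ge0 .\tag{3}$$
Moreover, the projection $F$ onto $b^{-1}(\operatorname{ran}Q)$ satisfies
$$\tfrac12\|F-P\|_2^2+\|F^\perp b^{-1}cF\|_2^2\le\operatorname{tr}A .\tag{4}$$

*Proof.* Since $b^*b\ge I$, the operator $b$ is invertible and $\|b^{-1}\|\le1$. Let $\mathrm{Gr}$ be the Grassmannian of rank $n$ projections. For $Q\in\mathrm{Gr}$ and $t\in[0,1]$, put
$$D_t(Q)=b^*Qb-t\,c^*Qc .$$
If $bx\in\operatorname{ran}Q$, then
$$\langle x,D_t(Q)x\rangle=\|bx\|^2-t\|Qcx\|^2\ge\|x\|^2+\|Q^\perp cx\|^2 .\tag{5}$$
If $bx\in\ker Q$, then $\langle x,D_t(Q)x\rangle\le0$. These two conditions on $x$ define subspaces of dimensions $n$ and $d-n$. By the min–max principle, $D_t(Q)$ has $n$ eigenvalues in $[1,\infty)$ and $d-n$ eigenvalues in $(-\infty,0]$.

Let $\chi(y)=\min(y_+,1)$. Then $\Theta_t(Q)=\chi(D_t(Q))$ is the projection onto the positive spectral subspace of $D_t(Q)$. It belongs to $\mathrm{Gr}$ and depends continuously on $(t,Q)$.

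The map $\Theta_0$ sends $Q$ to the projection onto $b^*(\operatorname{ran}Q)$, so it is a diffeomorphism of the closed connected manifold $\mathrm{Gr}$. The homotopic map $\Theta_1$ therefore has nonzero degree, and so it is surjective. Choose $Q$ with $\Theta_1(Q)=P$. The location of the eigenvalues of $D_1(Q)$ gives (3).

Sum (5), with $t=1$, over an orthonormal basis of $\operatorname{ran}F$. By (3),
$$n+\|Q^\perp cF\|_2^2\le\operatorname{tr}FD_1(Q)\le\operatorname{tr}FP+\operatorname{tr}A .$$
We have $n-\operatorname{tr}FP=\frac12\|F-P\|_2^2$. Also $F^\perp b^{-1}Q=0$, so $F^\perp b^{-1}cF=F^\perp b^{-1}Q^\perp cF$. Since $\|b^{-1}\|\le1$, (4) follows. ∎

## 3. A recursion for the partial trace

For a trace class operator $Y$ on $H_{\nu+\mu}$, define an operator on $H_\nu$ by
$$R_{\nu,\mu}Y=\operatorname{tr}_{H_\mu}(JYJ^*).$$
This map is positive, preserves the trace, and contracts the trace norm. Comparing powers of $\bar w$ in $Jk_w=k_w\otimes k_w$ gives
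$$Je_N=\sum_{i+j=N}\sqrt{\gamma_{ij}}\;e_i\otimes e_j,\qquad\gamma_{ij}=\binom{i+j}{i}\frac{(\nu)_i(\mu)_j}{(\nu+\mu)_{i+j}} .\tag{6}$$
In particular, if $Y$ is supported in $E_d$, then so is $R_{\nu,\mu}Y$.

By definition, $R_{\nu,\mu}$ maps $|k_w\rangle\langle k_w|$ to $|k_w\rangle\langle k_w|$. These projections span a dense subspace of the trace class. Indeed, if a bounded operator $X$ annihilates them all under the trace pairing, then the power series $\sum\kappa_i\kappa_jX_{ij}w^i\bar w^j$ vanishes, so $X=0$. Consequently,
$$R_{\nu,\mu}R_{\nu+\mu,\mu'}=R_{\nu,\mu+\mu'},\qquad R_{\nu,\mu}T_\Omega^{\nu+\mu}=T^\nu_\Omega .\tag{7}$$

For $\mu=1$ the map can be inverted explicitly. If $T=R_{\nu,1}Y$, then the matrix entries in the bases $(e_j)$ satisfy
$$\nu\,Y_{ij}=\sqrt{(\nu+i)(\nu+j)}\;T_{ij}-\sqrt{(i+1)(j+1)}\;T_{i+1,j+1}.\tag{8}$$
By density it suffices to check this for $Y=|k_w\rangle\langle k_w|$. There it follows from
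$$\sqrt{\nu+j}\,\kappa_j^\nu=\sqrt{j+1}\,\kappa^\nu_{j+1}=\sqrt\nu\,\kappa_j^{\nu+1}.$$
Summing (8) over $i=j<n$ gives $\nu\operatorname{tr}\Pi_nY=\nu\operatorname{tr}\Pi_nT-nT_{nn}$. Equivalently,
$$\operatorname{tr}\Pi_nT=\frac{\nu}{\nu+n}\operatorname{tr}\Pi_nY+\frac n{\nu+n}\operatorname{tr}\Pi_{n+1}T.\tag{9}$$
The eigenvalue sums satisfy the corresponding inequality.

**Proposition 2.** Let $\nu>0$, let $Y\ge0$ be trace class on $H_{\nu+1}$, and let $T=R_{\nu,1}Y$. For every $n\ge1$,
$$S_n(T)\le\frac\nu{\nu+n}S_n(Y)+\frac n{\nu+n}S_{n+1}(T).\tag{10}$$
If equality holds and $\lambda_{n-1}(T)>\lambda_n(T)$, then the span of the top $n$ eigenvectors of $T$ contains a coherent state.

*Proof. Step 1: finite support.* Suppose that $Y$, and hence $T$, is supported in $E_d$ with $d>n$. Identify both copies of $E_d$ with $\mathbb C^d$, and define operators on $\mathbb C^d$ by
$$be_j=\sqrt{(\nu+j)/\nu}\;e_j,\qquad ce_j=\sqrt{j/\nu}\;e_{j-1},\qquad ce_0=0 .$$
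Then
$$b^*b-c^*c=I,\qquad bb^*-cc^*\ge(1-1/\nu)I,$$
and (8) reads $Y=bTb^*-cTc^*$.

Let $P$ project onto $n$ top eigenvectors of $T$, and put $\theta=\lambda_n(T)\ge0$. Take $Q,A,C$ from Lemma 1, and let $D=b^*Qb-c^*Qc$. Then
$$S_n(Y)\ge\operatorname{tr}QY=\operatorname{tr}DT=\operatorname{tr}D(T-\theta)+\theta\operatorname{tr}D .$$
For the last term,
$$\operatorname{tr}D=\operatorname{tr}Q(bb^*-cc^*)\ge n-n/\nu .$$
The operator $T-\theta$ is at least $\lambda_{n-1}(T)-\theta$ on $\operatorname{ran}P$, and it is nonpositive on $\ker P$. So (3) gives
$$\operatorname{tr}D(T-\theta)\ge S_n(T)-n\theta+(\lambda_{n-1}(T)-\theta)\operatorname{tr}A .$$
Altogether,
$$S_n(Y)-S_n(T)+\frac n\nu\lambda_n(T)\ \ge\ \big(\lambda_{n-1}(T)-\lambda_n(T)\big)\operatorname{tr}A\ \ge\ 0 .\tag{11}$$
Since $\lambda_n(T)=S_{n+1}(T)-S_n(T)$, this proves (10).

*Step 2: general $Y$.* Put $Y_d=\Pi_dY\Pi_d$ and $T_d=R_{\nu,1}Y_d$. These converge to $Y$ and $T$ in trace norm, so (10) passes to the limit.

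*Step 3: equality.* Suppose that equality holds and $\lambda_{n-1}(T)>\lambda_n(T)$. Let $P_d,A_d,F_d$ be the operators obtained from Step 1 and Lemma 1 for $Y_d$. By (11), $\operatorname{tr}A_d\to0$. Because of the spectral gap, $P_d$ converges in norm to the projection $P$ onto the top $n$ eigenvectors of $T$. By (4), also $F_d\to P$.

The operator $b^{-1}c$ is the restriction to $E_d$ of the bounded operator $W$ on $H_\nu$ given by
$$We_0=0,\qquad We_j=\sqrt{j/(\nu+j-1)}\;e_{j-1}\quad(j\ge1).$$
Thus (4) gives $P^\perp WP=0$. The finite-dimensional space $\operatorname{ran}P$ is invariant under $W$, so it contains an eigenvector $x$, say $Wx=\zeta x$. This equation forces $x_j=x_0\kappa_j^\nu\zeta^j$. Since $\sum_j(\kappa_j^\nu)^2=\infty$, we have $|\zeta|<1$. Hence $x$ is a multiple of $k_{\bar\zeta}$. ∎

For positive trace class operators, write
$$Y\lhd Z\quad\text{if}\quad S_n(Y)\le\operatorname{tr}\Pi_nZ\ \text{ for all }n\ge1 .$$

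**Proposition 3.** Let $\nu>0$ and let $\mu$ be a positive integer. If $Y\lhd Z$ on $H_{\nu+\mu}$, then $R_{\nu,\mu}Y\lhd R_{\nu,\mu}Z$.

*Proof.* By (7) we may assume $\mu=1$. Put
$$\delta_n'=\operatorname{tr}\Pi_nZ-S_n(Y),\qquad\delta_n=\operatorname{tr}\Pi_nR_{\nu,1}Z-S_n(R_{\nu,1}Y).$$
Subtracting (10) for $Y$ from (9) for $Z$ gives
$$\delta_n\ge\frac\nu{\nu+n}\delta'_n+\frac n{\nu+n}\delta_{n+1}.\tag{12}$$
Since all $\delta_n'\ge0$, iteration gives $\delta_n\ge\delta_N\prod_{j=n}^{N-1}\frac j{\nu+j}$ for $N>n$. The sequence $\delta_N$ is bounded and the product tends to $0$. Hence $\delta_n\ge0$. ∎

We will combine this with summation by parts. Let $\rho\ge0$ be trace class with eigenvalues $p_j=\lambda_j(\rho)$, and let $P_n$ project onto its first $n$ eigenvectors. Then
$$\rho=\sum_{n\ge1}(p_{n-1}-p_n)P_n,\qquad\rho^\downarrow=\sum_{n\ge1}(p_{n-1}-p_n)\Pi_n,$$
with convergence in trace norm. So $T\lhd Z$ implies
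$$\operatorname{tr}\rho T=\sum_n(p_{n-1}-p_n)\operatorname{tr}P_nT\le\sum_n(p_{n-1}-p_n)S_n(T)\le\operatorname{tr}\rho^\downarrow Z.\tag{13}$$

## 4. Proof of Theorem B for integer $\mu$

Write $R=R_{\nu,\mu}$ and $\Psi(\rho)=J^*(\rho\otimes I)J$, so that $\operatorname{tr}Y\Psi(\rho)=\operatorname{tr}\rho\,RY$.

Let $Q$ be a projection of rank $n$ on $H_{\nu+\mu}$. Then $Q\lhd\Pi_n$, so $RQ\lhd R\Pi_n$ by Proposition 3. By (13),
$$\operatorname{tr}Q\Psi(\rho)=\operatorname{tr}\rho\,RQ\le\operatorname{tr}\rho^\downarrow R\Pi_n=\operatorname{tr}\Pi_n\Psi(\rho^\downarrow)\le S_n(\Psi(\rho^\downarrow)).$$
Maximizing over $Q$ proves (a).

The choice $Q=\Pi_n$ gives $R\Pi_n\lhd R\Pi_n$, and in particular $\|R\Pi_n\|\le\langle e_0,(R\Pi_n)e_0\rangle$. Since $\operatorname{tr}\rho^\downarrow=1$, (6) yields
$$\operatorname{tr}\rho^\downarrow R\Pi_n\le\operatorname{tr}\Pi_n\Psi(|e_0\rangle\langle e_0|)=\sum_{j<n}\gamma_{0j}.$$
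The numbers $\gamma_{0j}=(\mu)_j/(\nu+\mu)_j$ are the eigenvalues of $\Psi(|e_0\rangle\langle e_0|)$ in decreasing order. By covariance, every coherent state has the same output spectrum. This proves (b) for integer $\mu$, and with it the conjecture of Lieb and Solovej. Real $\mu$ is treated in Section 7. ∎

## 5. Proof of Theorem C

Let $B_s(w)$ be the hyperbolic disc with centre $w$ and measure $s$. Put $x=s/(1+s)$ and $B_s=B_s(0)=\{|z|^2<x\}$. By rotation invariance, $T^\nu_{B_s}$ is diagonal, with entries
$$\tau_j^\nu=\frac{(\nu)_j}{j!}\int_0^xy^j(1-y)^{\nu-2}\,dy .$$
Integrating the derivative of $y^j(1-y)^{\nu-1}$ over $[0,x]$ gives
$$\tau^\nu_{j-1}-\tau^\nu_j=\frac{(\nu)_{j-1}}{j!}\,x^j(1-x)^{\nu-1}>0\qquad(j\ge1).\tag{14}$$
So the entries decrease strictly, and all discs give equality in Theorem C.

For $\beta>1$, let $X$ be a negative binomial random variable with
$$\mathbb P(X=j)=\frac{(\beta-1)_j}{j!}\,x^j(1-x)^{\beta-1}.$$
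It has mean $(\beta-1)s$ and variance $(\beta-1)s(1+s)$. Since $\tau_j^\beta\to0$ as $j\to\infty$, (14) gives
$$(\beta-1)\tau_j^\beta=\mathbb P(X>j).\tag{15}$$

**The inequality.** Let $\beta=\nu+\mu$ with $\mu$ a positive integer. Put $N=\lceil(\beta-1)s\rceil$ and $Z=\Pi_N/(\beta-1)$ on $H_\beta$. By (1), $T_\Omega^\beta\le(\beta-1)^{-1}I$, and its trace is $s\le N/(\beta-1)$. Hence $T^\beta_\Omega\lhd Z$. Proposition 3 and (7) give
$$S_n(T_\Omega^\nu)\le\operatorname{tr}\Pi_nR_{\nu,\mu}Z\le\operatorname{tr}\Pi_nT^\nu_{B_s}+\|Z-T^\beta_{B_s}\|_1 .$$
By (15), the trace norm on the right satisfies
$$\|Z-T_{B_s}^\beta\|_1=\frac{\mathbb E|X-N|}{\beta-1}\le\frac{1+\sqrt{(\beta-1)s(1+s)}}{\beta-1}.$$
Letting $\mu\to\infty$ proves the inequality. In other words,
$$T^\nu_\Omega\lhd T^\nu_{B_s}\qquad\text{for every }\nu>0.\tag{16}$$

**The case of equality.** Put $\delta_l^\beta=\sum_{j<l}\tau_j^\beta-S_l(T_\Omega^\beta)$. These numbers are nonnegative by (16). Suppose that $\delta^\nu_n=0$. By (12),
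$$\delta_n^\beta\ge\frac\beta{\beta+n}\delta_n^{\beta+1}+\frac n{\beta+n}\delta_{n+1}^\beta .$$
By induction, all three deficits in this inequality vanish for every $\beta\in\{\nu,\nu+1,\dots\}$. In view of (9), equality then holds in (10), with $\beta$ in place of $\nu$, for $Y=T_\Omega^{\beta+1}$ and $T=T^\beta_\Omega$. From $\delta^\beta_n=0$ and $\delta^\beta_{n\pm1}\ge0$ we also get
$$\lambda_{n-1}(T_\Omega^\beta)\ge\tau^\beta_{n-1}>\tau_n^\beta\ge\lambda_n(T^\beta_\Omega).$$
By Proposition 2, the span of the top $n$ eigenvectors of $T^\beta_\Omega$ contains a coherent state $k_{w_\beta}\in H_\beta$.

For $\beta>1$ the operator $I-(\beta-1)T_\Omega^\beta$ is positive. Its expectation in $k_{w_\beta}$ is therefore at most its trace over that span. By (1) and (15),
$$(\beta-1)\int_{\mathbb D\setminus\Omega}|\langle k_z,k_{w_\beta}\rangle|^2\,dm(z)\le\sum_{j<n}\mathbb P(X\le j)\le C_{n,s}\,\beta^{n-1}(1+s)^{-\beta}.$$
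On $B_r(w_\beta)$ the integrand is at least $(1+r)^{-\beta}$. So for each $r<s$,
$$m(B_r(w_\beta)\setminus\Omega)\le\frac{C_{n,s}\,\beta^{n-1}}{\beta-1}\Big(\frac{1+r}{1+s}\Big)^\beta\longrightarrow0\qquad(\beta\to\infty).$$
Since $r<s$ is arbitrary and $m(\Omega)=s$, it follows that $m(B_s(w_\beta)\,\triangle\,\Omega)\to0$.

The points $w_\beta$ stay in a compact subset of $\mathbb D$. Otherwise a subsequence of the discs would leave every compact set, and the measure of their intersection with $\Omega$ would tend to $0$. If $w$ is a limit point, then $\Omega=B_s(w)$ up to a null set. ∎

## 6. Proof of Theorem A

By (13) and (16), every set $\Omega$ of finite measure $s$ satisfies
$$\int_\Omega u_\rho\,dm=\operatorname{tr}\rho T^\nu_\Omega\le\operatorname{tr}\rho^\downarrow T^\nu_{B_s}=\int_{B_s}u_{\rho^\downarrow}\,dm.\tag{17}$$

**Part (a).** As $|w|\to1$, $k_w\to0$ weakly. Since $\rho$ is compact, $u_\rho(w)\to0$. So $\Omega=\{u_\rho>t\}$ has finite measure $s$, and (17) gives
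$$\int(u_\rho-t)_+\,dm=\int_\Omega(u_\rho-t)\,dm\le\int_{B_s}(u_{\rho^\downarrow}-t)\,dm\le\int(u_{\rho^\downarrow}-t)_+\,dm .$$
Translates of $\rho^\downarrow$ give equality, because $m$ is invariant.

Conversely, suppose that equality holds for some $t<\|\rho\|=u_{\rho^\downarrow}(0)$. The right side is positive, so $s>0$. Equality in (13) gives
$$\operatorname{tr}P_nT^\nu_\Omega=S_n(T^\nu_\Omega)=\sum_{j<n}\tau^\nu_j\qquad\text{whenever }p_{n-1}>p_n .$$
There is at least one such $n$, so $\Omega$ is a disc by Theorem C. After translating $\rho$, we may assume $\Omega=B_s$. By (14), $\Pi_n$ is the only rank $n$ projection that attains $S_n(T_{B_s}^\nu)$. Hence $P_n=\Pi_n$ whenever $p_{n-1}>p_n$, and so $\rho=\rho^\downarrow$.

**Part (b).** Let $\Delta(t)\ge0$ be the right side minus the left side in (a). For $0<\varepsilon<p_0=\|\rho\|$, let $G_\varepsilon$ be obtained from $G$ by replacing its graph over $[0,\varepsilon]$ with the chord. Then $G_\varepsilon$ is convex, $|G_\varepsilon(y)|\le C_\varepsilon y$, and
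$$G_\varepsilon(y)=\frac{G(\varepsilon)}{\varepsilon}\,y+\int_{[\varepsilon,p_0)}(y-t)_+\,dG'_\varepsilon(t).$$
The measure $dG'_\varepsilon$ is positive and equals $dG'$ on $(\varepsilon,p_0)$. By (1), both $u_\rho$ and $u_{\rho^\downarrow}$ have integral $\operatorname{tr}\rho/(\nu-1)$. So for $\varepsilon<\eta<p_0$,
$$\int G_\varepsilon(u_\rho)\,dm+\int_{(\eta,p_0)}\Delta(t)\,dG'(t)\le\int G_\varepsilon(u_{\rho^\downarrow})\,dm .$$
As $\varepsilon\downarrow0$ we have $G_\varepsilon\downarrow G$. By monotone convergence the same inequality holds for $G$, with the integrals over $\mathbb D$ taking values in $[-\infty,\infty)$.

If $G$ is not linear, then $dG'$ has positive mass on some interval $(\eta,p_0)$. Equality with finite integrals then forces $\Delta(t)=0$ for some $t\in(\eta,p_0)$, and part (a) applies. ∎

## 7. Orthonormal systems, and Theorem B for real $\mu$

**Corollary E.** Let $\nu,\mu>0$ with $\nu+\mu>1$. If $(f_i)_{i<l}$ is orthonormal in $H_\nu$ and $(g_j)_{j<n}$ is orthonormal in $H_\mu$, then
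$$\sum_{i<l}\sum_{j<n}\|f_ig_j\|^2_{H_{\nu+\mu}}\le\sum_{i<l}\sum_{j<n}\binom{i+j}i\frac{(\nu)_i(\mu)_j}{(\nu+\mu)_{i+j}} .$$
Equality holds for $f_i=e_i$ and $g_j=e_j$.

The case $l=n=1$ is Burbea's product inequality [3], which underlies the main theorem of [15].

*Proof.* Let $P$ and $Q$ project onto the spans of the two systems. By (1), the left side equals $(\nu+\mu-1)\int u_Pu_Q\,dm$.

Write $u^\#$ for the decreasing rearrangement of $u$ on $(0,\infty)$ with respect to $m$. By (17), $\int_0^su_P^\#\le\int_0^su_{\Pi_l}^\#$ for all $s$, and likewise for $Q$ and $\Pi_n$. The Hardy–Littlewood inequality and two applications of Hardy's lemma give
$$\int u_Pu_Q\,dm\le\int_0^\infty u_P^\#u_Q^\#\le\int_0^\infty u_{\Pi_l}^\#u_{\Pi_n}^\#=\int u_{\Pi_l}u_{\Pi_n}\,dm .$$
The last equality holds because both functions are radial and decreasing. Indeed, on $H_\nu$ and with $y=|w|^2$,
$$\frac{d}{dy}u_{\Pi_l}=-\frac{(\nu)_l}{(l-1)!}\,y^{l-1}(1-y)^{\nu-1}.$$
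Finally, $\|e_ie_j\|_{H_{\nu+\mu}}^2=\gamma_{ij}$ by (6). ∎

*Proof of Theorem B(b) for real $\mu>0$.* Since $S_n$ is convex and continuous, it suffices to treat $\rho=|f\rangle\langle f|$. Let $M:H_\mu\to H_{\nu+\mu}$ be multiplication by $f$. Then $J^*(\rho\otimes I)J=MM^*$, which has the same nonzero eigenvalues as $M^*M$. Corollary E with $l=1$ says precisely that $S_n(M^*M)\le\sum_{j<n}\gamma_{0j}$. ∎

For $0<\nu<1$, $H_\nu$ is a weighted Dirichlet space, and Theorem A has a boundary form.

**Corollary F.** Let $0<\nu<1$, and let $f_1,\dots,f_n$ be orthonormal in $H_\nu$. Then
$$\sup_{r<1}\left(\int_0^{2\pi}\Big(\sum_{i=1}^n|f_i(re^{\mathrm i\theta})|^2\Big)^{1/\nu}\frac{d\theta}{2\pi}\right)^{\nu}\le\sum_{j<n}\frac{(\nu)_j}{j!},$$
with equality for $e_0,\dots,e_{n-1}$.

The case $n=1$ is the contractive embedding of $H_\nu$ in the Hardy space $H^{2/\nu}$, proved by Llinares [16].

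*Proof.* Let $\Lambda$ denote the right side, and let $V=\sum|f_i|^2$. For $q>1/\nu$ the function $V^q$ is subharmonic, so its circular means $\mathcal M_q(r)$ increase with $r$. Let $P$ project onto the span of the $f_i$. Integrating Theorem A(a) against $q(q-1)t^{q-2}\,dt$ gives $\int u_P^q\,dm\le\int u_{\Pi_n}^q\,dm$.

Now $u_P=(1-|w|^2)^\nu V$ and $u_{\Pi_n}\le(1-|w|^2)^\nu\Lambda$. Hence
$$\mathcal M_q(r)(1-r^2)^{\nu q-1}\le(\nu q-1)\int u_P^q\,dm\le\Lambda^q .$$
Letting $q\downarrow1/\nu$ gives the claim. ∎

The fixed-spectrum channel statement, Theorem B(a), is proved here only for integer $\mu$. This includes all the channels defined in [15].

## References

1. L. D. Abreu, *The isoperimetric inequality for the Ky Fan norm*, arXiv:2607.28376.
2. L. D. Abreu, *Isospectral majorization and isoperimetric inequalities for coherent states on the Bloch sphere*, arXiv:2608.12248.
3. J. Burbea, *Sharp inequalities for holomorphic functions*, Illinois J. Math. 31 (1987).
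4. G. De Palma, *The Wehrl entropy has Gaussian optimizers*, Lett. Math. Phys. 108 (2018).
5. G. De Palma, D. Trevisan, V. Giovannetti, *Passive states optimize the output of bosonic Gaussian quantum channels*, IEEE Trans. Inform. Theory 62 (2016).
6. A. Douady, C. J. Earle, *Conformally natural extension of homeomorphisms of the circle*, Acta Math. 157 (1986).
7. R. L. Frank, *Sharp inequalities for coherent states and their optimizers*, Adv. Nonlinear Stud. 23 (2023).
8. J. Gómez, D. Kalaj, P. Melentijević, J. P. G. Ramos, *Uniform stability of concentration inequalities and applications*, arXiv:2411.16010.
9. R. van Haastrecht, *Functional calculus of quantum channels for the holomorphic discrete series of SU(1,1)*, arXiv:2408.13083.
10. J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris 270 (1970).
11. D. Kalaj, *The Gromov–Ros conjecture for rank-one symmetric spaces of noncompact type*, arXiv:2607.20055.
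12. A. Kulikov, *Functionals with extrema at reproducing kernels*, Geom. Funct. Anal. 32 (2022).
13. A. Kulikov, F. Nicola, J. Ortega-Cerdà, P. Tilli, *A monotonicity theorem for subharmonic functions on manifolds*, arXiv:2212.14008.
14. E. H. Lieb, J. P. Solovej, *Proof of an entropy conjecture for Bloch coherent spin states and its generalizations*, Acta Math. 212 (2014).
15. E. H. Lieb, J. P. Solovej, *Wehrl-type coherent state entropy inequalities for SU(1,1) and its AX+B subgroup*, arXiv:1906.00223.
16. A. Llinares, *Contractive inequalities between Dirichlet and Hardy spaces*, Rev. Mat. Iberoam. 40 (2024).
17. F. Nicola, F. Riccardi, P. Tilli, *The isoperimetric inequality for partial sums of Toeplitz eigenvalues in the Fock space*, arXiv:2503.07069.
18. J. P. G. Ramos, P. Tilli, *A Faber–Krahn inequality for wavelet transforms*, Bull. Lond. Math. Soc. 55 (2023).
19. R. Reuvers, *Minimal output entropy for the channels that add or remove a box of a Young diagram, and a Pauli principle for every permutation symmetry*, arXiv:2609.33498.
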